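\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage, amssymb, hyperref}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\calM}{\mathcal M}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}

\title{Isotriviality from finite symplectic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that a smooth family of canonically polarized manifolds of positive geometric genus is isotrivial whenever its symplectic monodromy is finite. The fibers may have any dimension, the base need not be complete, and no Torelli theorem is assumed. In particular, such a family over a simply connected quasi-projective variety is isotrivial. We also prove a birational version for arbitrary polarizations. The proof closes up each degeneration of the family to a symplectic manifold over the sphere and studies its Gromov--Witten invariants.
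\end{abstract}

\maketitle

\section{Introduction}

A smooth family of polarized complex manifolds $f : U \to T$ is locally trivial as a family of symplectic manifolds. If $(X,\omega)$ denotes one fiber, we therefore have a \emph{symplectic monodromy} representation
$$
\pi_1(T) \to \pi_0\,\Symp(X,\omega).
$$
For curves of genus at least two, Teichm\"uller theory shows that the image is infinite unless the family is isotrivial. The same holds for fibers satisfying the infinitesimal Torelli theorem, since a polarized variation of Hodge structure with finite monodromy over a variety is isotrivial. In general, however, a variety can move while its periods stay fixed. This leaves the following problem.

\begin{question}\label{q:main}
Does every non-isotrivial smooth family of canonically polarized manifolds have infinite symplectic monodromy?
\end{question}

We answer this in every dimension for fibers that carry a holomorphic form of top degree.

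\begin{theorem}[See Corollary \ref{cor:canonical}]\label{intro:canonical}
Let $U \to T$ be a smooth family of canonically polarized manifolds over a connected quasi-projective variety. Suppose that a fiber, or a finite \'etale cover of a fiber, has $p_g > 0$. If the symplectic monodromy has finite image, then all fibers are isomorphic.
\end{theorem}

This follows from a statement that allows other polarizations, non-minimal fibers and smaller Kodaira dimension.

\begin{theorem}[See Theorem \ref{thm:main}]\label{intro:main}
Let $U \to C$ be a smooth polarized family over a smooth curve, whose geometric generic fiber has a good minimal model. Suppose that a fiber $X$ has $p_g(X) > 0$, and that either $b_1(X) = 0$ or some Chern number of $X$ is nonzero. If the symplectic monodromy has finite image, then the family is birationally isotrivial.
\end{theorem}

Let us outline the argument. After a base change, the monodromy is trivial and there is a semistable model $Y \to B$ over a complete curve. A top degree holomorphic form on $X$ extends to a holomorphic form $\alpha$ on $Y$. If the family varies birationally, positivity of $K_{Y/B}$ gives
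$$
\int_Y c_1(K_{Y/B}) \cup \alpha \cup \bar\alpha \neq 0 .
$$
On the other hand, we can use a symplectic trivialization to close up a neighborhood of each singular fiber to a symplectic manifold $P \to \PP^1$. For a suitable choice of $\alpha$, the integral is the sum of the corresponding integrals over these manifolds. We show that $P$ has a nonzero count of sections through a point (Theorem \ref{thm:sections}). Associativity of the quantum product then forces the integral over $P$ to vanish (Theorem \ref{thm:vanishing}).

The singular fibers are arbitrary, and they typically contain many rational curves. In both steps we control these curves using the fact that a uniruled variety has no holomorphic form of top degree.

\subsection{Symplectic monodromy versus periods}

There are canonically polarized surfaces with $p_g = K^2 = 1$ whose period map has positive dimensional fibers \cite{Cat79, Tod80}, and products give examples in higher dimensions. By Theorem \ref{intro:canonical}, such a failure of Torelli is always recorded by symplectic topology. Indeed, suppose a non-isotrivial canonically polarized family with $p_g > 0$ has finite monodromy on cohomology. Then the kernel of $\pi_0\,\Symp(X,\omega) \to \mathrm{Aut}\, H^*(X,\Z)$ is infinite.

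Symplectic mapping classes that are invisible to cohomology have been found in the monodromy of particular degenerations, notably by Seidel \cite{Sei08}. See also McLean \cite{McL19} for the Floer theory of the monodromy of isolated hypersurface singularities. Our results need no information on how the family degenerates.

\subsection{Fundamental groups}

Bases of non-isotrivial families are known to be hyperbolic in several senses (see e.g.\ \cite{VZ01}). Lu, Sun and Zuo \cite{LSZ} propose that they should also have large fundamental groups. They give evidence in the presence of infinitesimal Torelli and for certain elliptic surfaces. We obtain the following.

\begin{cor}[See Corollary \ref{cor:applications}]
A smooth family of canonically polarized manifolds with $p_g > 0$ over a connected quasi-projective variety with finite fundamental group is isotrivial.
\end{cor}

\subsection{Counting sections}

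For a Hamiltonian fibration over $\PP^1$ \emph{without} singular fibers, the count of sections is the invertible element of quantum cohomology introduced by Seidel \cite{Sei97} (see also \cite{LMP99, McD00, AMS21}). One proves invertibility by gluing the fibration to its mirror image. McDuff \cite{McD00, McD10} combined this with associativity to constrain the cohomology ring of the total space. We use both ideas. The new difficulty is that the mirror image of a singular fiber is not symplectic.

Pieloch \cite{Pie24} used symplectic cohomology to produce rational curves in projective families over $\PP^1$ with at most two singular fibers. Our use of a holomorphic form to find a non-uniruled component of a degeneration is as in \cite{KLSV18}.

\subsection{Geometric genus zero}

We do not answer Question \ref{q:main} when every finite \'etale cover of the fiber has $p_g = 0$. In that case we cannot rule out that all components of a singular fiber are uniruled, and we have no substitute for $\alpha$ in Section \ref{sec:isotriviality}.

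\subsection{Conventions}

We work over $\C$, and cohomology has complex coefficients unless stated otherwise. Fibers are connected of dimension $n \geq 1$. We use the same symbol for a closed form or a divisor and for its cohomology class.

\section{Families of polarized manifolds}

We first collect the facts we need from algebraic geometry.

\begin{definition}
A \textbf{smooth polarized family} is a smooth projective morphism $f : U \to T$ with connected fibers, together with an $f$-ample line bundle $L$. It is \textbf{canonically polarized} if $L = K_{U/T}$.
\end{definition}

The fiberwise K\"ahler forms representing $c_1(L)$ form a convex set. By Moser's theorem they make $f$ into a symplectic fiber bundle, uniquely up to isomorphism. This defines the symplectic monodromy. It commutes with base change and is unchanged if $L$ is replaced by a positive power.

\begin{definition}
A family is \textbf{birationally isotrivial} if its variation in the sense of Viehweg is zero, that is, if it becomes birational to a product after a generically finite base change.
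\end{definition}

\begin{theorem}[\cite{Kaw85, Vie83}; see also \cite{Kol87}]\label{thm:positivity}
Let $f : Y \to B$ be a fibration of a smooth projective variety over a smooth projective curve, with fiber class $F$. Suppose that the geometric generic fiber has a good minimal model and that $f$ is not birationally isotrivial. Then $K_{Y/B} - cF$ is numerically equivalent to an effective $\Q$-divisor for some rational $c > 0$.
\end{theorem}

Varieties of general type have good minimal models by \cite{BCHM10}.

\begin{remark}\label{rmk:model}
Let $U \to C$ be a smooth polarized family over a curve with finite symplectic monodromy. After replacing $C$ by a finite cover of a dense open subset, we may assume that:
\begin{enumerate}
\item $C$ is affine and the symplectic monodromy is trivial;
\item the family extends to $f : Y \to B$, where $Y$ and $B$ are smooth and projective, and the fibers over $S = B \setminus C$ are reduced simple normal crossings divisors;
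\item $Y$ has a K\"ahler form $\Omega$ whose class on $U$ is a positive integer multiple of $c_1(L)$.
\end{enumerate}
To see this, embed $U$ in $\PP^N \times C$ using a power of $L$, take the closure, and apply semistable reduction \cite{KKMS73}. Apart from base change and normalization, this only blows up ideals supported over $S$, which gives (3).
\end{remark}

\begin{prop}\label{prop:restrict}
Let $\alpha$ be a holomorphic $n$-form on a smooth projective variety $Y$, and let $R \subset Y$ be a Zariski closed subset of dimension at most $n$.
\begin{enumerate}
\item For every divisor $K$ on $Y$, the class $K \cup \alpha$ vanishes in $H^{n+2}(R)$.
\item If $R$ is a union of rational curves, then $\alpha$ vanishes in $H^n(R)$.
\end{enumerate}
The same statements hold for $\bar\alpha$.
\end{prop}

\begin{proof}
We use the mixed Hodge structure on $H^*(R)$ \cite{Del74}. The class in (1) lies in $F^{n+1}H^{n+2}(R) = 0$.

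For (2), let $\widetilde R \to R$ be a resolution. Every component of $\widetilde R$ is uniruled of dimension at most $n$, so $\alpha$ pulls back to zero. The kernel of $H^n(R) \to H^n(\widetilde R)$ is $W_{n-1}$, and $F^n \cap W_{n-1} = 0$.
\end{proof}

We will apply (2) to the union of all rational curves of bounded degree in a fiber of $f$. This union is Zariski closed, since it is the image of a projective space of pointed stable maps.

\section{Gromov--Witten invariants in genus zero}

Let $P$ be a closed symplectic manifold of real dimension $2n+2$ with a tame almost complex structure $J$. For $A \in H_2(P,\Z)$, the virtual fundamental class of the space of genus zero stable maps defines invariants $\langle x_1, \ldots, x_k \rangle_A$. We refer to \cite{FO99, LT98}, and to \cite{Par16, AMS21} for later constructions of the virtual class.

The invariants are graded symmetric, are unchanged by deformation, and agree with the ordinary count when the moduli space is regular. For $A = 0$ the three-point invariant is $\int_P x_1 \cup x_2 \cup x_3$. We also use the following standard properties.

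\begin{itemize}
\item \emph{Dimension.} The invariant vanishes unless $\sum \deg x_j = 2(n - 2 + c_1(P)\cdot A + k)$.
\item \emph{Divisor.} If $D \in H^2(P)$ and $A \ne 0$, then $\langle D, x_1, \ldots, x_k\rangle_A = (D\cdot A)\langle x_1, \ldots, x_k\rangle_A$.
\item \emph{Support.} The invariant vanishes if $x_1 \times \cdots \times x_k$ vanishes on a neighborhood of the image of the evaluation map in $P^k$.
\item \emph{Associativity.} Define $(x*y)_A$ by $\int_P (x*y)_A \cup z = \langle x,y,z\rangle_A$. Then
$$
\sum_{A_1 + A_2 = A} \langle (x_1 * x_2)_{A_1}, x_3, x_4\rangle_{A_2}
$$
is graded symmetric in $x_1, \ldots, x_4$.
\end{itemize}

Finally, we need the gluing theorem for sections. Let
$$
\calQ = \overline{\{uv = \epsilon\}} \subset \PP^1 \times \PP^1 \times \{|\epsilon| < 1\}
$$
be the standard family of conics $Q_\epsilon$. Its central fiber is the union of $Q' = \{v = 0\}$ and $Q'' = \{u = 0\}$. Let $\calZ \to \calQ$ be a pseudoholomorphic submersion from an almost complex manifold. We assume that the almost complex structure is tamed by a symplectic form near any given compact set.

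\begin{definition}
A \textbf{stable section} over $Q_\epsilon$, $Q'$ or $Q''$ is a genus zero stable map to $\calZ$ that projects onto this curve, with degree one on each of its components.
\end{definition}

\begin{theorem}[Gluing; see \cite{FO99, LT98, McD00}]\label{thm:gluing}
Let $\zeta_\epsilon \in \calZ$, for $0 \le \epsilon \le \epsilon_0$, be a smooth path of points over $Q_\epsilon$, with $\zeta_0$ lying over $Q' \setminus Q''$. Let $\calM = \bigcup \calM_\epsilon$ be a compact open subset of the space of stable sections over these curves with a marked point mapping to $\zeta_\epsilon$. Suppose that
$$
\calM_0 = \bigsqcup_a \calM'_a \times_V \calM''_a .
$$
Here $V$ is an open subset of the fiber of $\calZ$ over the node, $\calM'_a$ is a compact open set of stable sections over $Q'$ through $\zeta_0$, and $\calM''_a$ is an open set of stable sections over $Q''$. Both are assumed to map properly to $V$ by evaluation over the node. Then for small $\epsilon > 0$,
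$$
\deg\, [\calM_\epsilon]^{\vir} = \sum_a \ev_*[\calM'_a]^{\vir} \cdot \ev_*[\calM''_a]^{\vir},
$$
where the product pairs the homology of $V$ with its Borel--Moore homology.
\end{theorem}

\begin{remark}
This is the gluing at one node that underlies the splitting axiom and the composition law for Seidel elements. The references state it for closed targets, and we use the local form above. Closedness serves only to make the moduli spaces compact, since each Kuranishi chart is built near a single curve.

Explicitly, the charts along $\calM_0$ are fiber products over $V$ of charts for the two factors, times the gluing parameter $\epsilon$. Choose transverse multisections on the factors whose zero sets are transverse over $V$, and extend them in the gluing parameter. By compactness these charts cover $\calM_\epsilon$ for small $\epsilon$. The weighted number of zeros is then the same as at $\epsilon = 0$.
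\end{remark}

\section{Closed symplectic manifolds from degenerations}\label{sec:capping}

From now until Theorem \ref{thm:vanishing}, we fix $f : Y \to B$ and $\Omega$ as in Remark \ref{rmk:model}. Let $X$ be a fiber over $C$ and put $\omega = \Omega|_X$. We assume that $p_g(X) > 0$, and that $b_1(X) = 0$ or some Chern number of $X$ is nonzero.

The curve $C$ retracts onto a graph and the monodromy is trivial, so $U \to C$ is a trivial symplectic bundle. We fix a smooth map
$$
r : U \to X
$$
that is the identity on $X$ and a symplectomorphism on every fiber. Then
$$
H^k(U) = r^*H^k(X) \oplus \big(r^*H^{k-1}(X) \otimes H^1(C)\big).
$$

\subsection{From trivializations to Hodge structures}

Although $r$ is not holomorphic, it respects Hodge theory. The proof is a version of the hard Lefschetz argument of Blanchard and Deligne \cite{Del68}.

\begin{prop}\label{prop:hodge}
\leavevmode
\begin{enumerate}
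\item The form $\Omega - r^*\omega$ is exact over a small punctured disc around each $p \in S$.
\item For every $x \in H^*(X)$, the class $r^*x$ extends to $Y$. If $x \in H^{n,0}(X)$, then there is an extension in $H^{n,0}(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\Omega = r^*\omega + \theta$ in $H^2(U,\Q)$, where $\theta \in G \otimes H^1(C)$ and $G = r^*H^1(X)$. We claim that $\theta \in F^1 \cap W_2$. This is clear if $b_1(X) = 0$.

Otherwise, let $\gamma \in H^{2n}(U)$ be a monomial in the Chern classes of $T_{U/C}$ with nonzero degree on $X$. Since $dr$ identifies $T_{U/C}$ with $r^*T_X$ as symplectic vector bundles, $\gamma$ is pulled back from $X$. Hence $G$ is the kernel of multiplication by $\gamma$ on $H^1(U)$. It is therefore a mixed Hodge substructure, and it is pure of weight one because it restricts isomorphically to $H^1(X)$.

Now consider
$$
\Phi : G \otimes H^1(C) \to \mathrm{Hom}\big(G, H^{2n+1}(U)\big), \qquad \Phi(\theta')(x) = n\,\theta' \cup \Omega^{n-1} \cup x .
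$$
This is a morphism of mixed Hodge structures of type $(n-1,n-1)$, and it is injective by hard Lefschetz on $X$. Since $\theta^2 = 0$ and $r^*\omega^n \cup G = 0$, the element $\Phi(\theta)$ is multiplication by $\Omega^n$. So $\Phi(\theta)$ lies in $F^n \cap W_{2n}$, and the claim follows by strictness.

As $W_1H^1(C) = H^1(B)$, we conclude that $\theta \in G \otimes H^1(B)$. This proves (1).

The claim also shows that $r^*\omega$ is a rational class in $F^1 \cap W_2$. For $k \leq n$, hard Lefschetz identifies the kernel of $(r^*\omega)^{n-k+1}$ on $H^k(U)$ with $r^*H^k_{\mathrm{prim}}(X)$. This is thus a mixed Hodge substructure, and it restricts isomorphically to $H^k_{\mathrm{prim}}(X)$. By the Lefschetz decomposition, $r^*$ is a morphism of mixed Hodge structures in every degree. Since $H^k(Y) \to W_kH^k(U)$ is a surjection of Hodge structures \cite{Del71}, we obtain (2).
\end{proof}

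We fix a holomorphic $n$-form $\alpha$ on $Y$ such that $\alpha|_X \neq 0$ and $\alpha|_U = r^*(\alpha|_X)$ in cohomology.

\subsection{From singular fibers to closed manifolds}

Let $p \in S$, and let $t$ be a coordinate on a small disc $\{|t| < 3\}$ centered at $p$. We choose these discs to be pairwise disjoint. Over the punctured disc, the map $(r,t)$ identifies $Y$ with a product.

\begin{definition}
The \textbf{capped degeneration} at $p$ is the closed manifold
$$
P = P_p = f^{-1}\{|t| < 3\} \ \cup\ \big(X \times (\PP^1 \setminus \{0\})\big),
$$
glued by $(r,t)$. We again write $f : P \to \PP^1$ for the projection and $F$ for the fiber class. We let $X_0$ be the fiber over $0$, and we put $P^\circ = P \setminus \mathrm{Sing}(X_0)$.
\end{definition}

By Proposition \ref{prop:hodge}(1), we have $\Omega = r^*\omega + d\lambda$ over the punctured disc. Multiply $\lambda$ by a function of $t$ that is $1$ for $|t| \leq 1$ and $0$ for $|t| \geq 2$. This produces a closed form on $P$, still denoted by $\Omega$, that restricts to $\omega$ on every fiber other than $X_0$.

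On $P^\circ$, call the $\Omega$-orthogonal complement of $\ker df$ the \emph{horizontal} distribution. Choose an $\Omega$-compatible complex structure on $\ker df$ that is the given one over $|t| \le 1$, and lift the complex structure of $\PP^1$ to the horizontal distribution. Over $|t| \leq 1$ we recover the complex structure of $Y$, so we get an almost complex structure $J$ on all of $P$.

Let $\beta$ be the Fubini--Study form on $\PP^1$. For $m \gg 0$, the form $\Omega + mf^*\beta$ is symplectic and tames $J$. We put
$$
K = 2F - c_1(P) \in H^2(P).
$$
Let $\iota : X \to P$ be the inclusion of a fiber over a point with $0 < |t| < 1$, identified with $X$ by $r$.

\begin{prop}\label{prop:sum}
The map $\iota^*$ is surjective. Moreover, each $P_p$ carries a class $\alpha \in H^n(P_p)$ that agrees with the class of the form $\alpha$ over $|t| \le 1$, such that
$$
\int_Y K_{Y/B} \cup \alpha \cup \bar\alpha = \sum_{p \in S} \int_{P_p} K \cup \alpha \cup \bar\alpha .
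$$
\end{prop}

\begin{proof}
Let $U_0 \subset Y$ be the part lying outside the discs $\{|t| < 1\}$, and let $Y' = Y \cup_{U_0} X$ be the pushout along $r$. There is a quotient map $c : Y \to Y'$. There are also maps $c_p : P_p \to Y'$, which project $X \times \{|t| \geq 1\}$ to $X$. We have $c_*[Y] = \sum c_{p*}[P_p]$, because this holds in $H_{2n+2}(Y',X)$ and $H_{2n+2}(X) = 0$.

By Mayer--Vietoris, a class on $Y$ that restricts to $r^*x$ on $U$ comes from a class on $Y'$ that restricts to $x$ on $X$. We apply this to the classes of Proposition \ref{prop:hodge}(2) and pull back by $c_p$. This proves surjectivity of $\iota^*$ and defines $\alpha$ on $P_p$.

Finally, $dr$ gives an isomorphism of topological line bundles $K_{Y/B}|_U \cong r^*K_X$. So $K_{Y/B}$ descends to a line bundle on $Y'$, and its pullback to $P_p$ is the relative canonical bundle, whose class is $K$. The formula follows.
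\end{proof}

\section{Sections of a capped degeneration}\label{sec:sections}

Our goal in this section is the following nonvanishing statement.

\begin{theorem}\label{thm:sections}
There is a real number $a$ such that
$$
n_a := \sum_{F \cdot \sigma = 1,\ \Omega\cdot\sigma = a} \langle \pt \rangle_\sigma \neq 0 .
$$
\end{theorem}

We degenerate a trivial fibration to the union of $P$ and its mirror image. The degeneration is badly behaved along $\mathrm{Sing}(X_0)$, but we will see that sections through a well chosen point stay away from this locus.

\subsection{Doubling the base}

Consider the smooth map
$$
g : \calQ \to \PP^1, \qquad g(u,v) = u + \bar v .
$$
It is a diffeomorphism on each of $Q'$ and $Q''$. From now on $\epsilon$ is real and nonnegative. On $Q_\epsilon$ we then have $|g| = |u| + |v|$. For $\epsilon > 0$, the map $g|_{Q_\epsilon}$ is at most two-to-one and misses $0$.

Let $\calZ = \calQ \times_{\PP^1} P^\circ$. It inherits the form $\Omega$, the vertical complex structure and the horizontal distribution from $P^\circ$. Lifting the complex structure of $\calQ$ horizontally makes $\calZ \to \calQ$ a pseudoholomorphic submersion. Near any compact set, the almost complex structure is tamed by the sum of $\Omega$ and a large K\"ahler form from $\calQ$. Over $Q'$ we recover $(P^\circ, J)$.

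Near a point of $X_0$ we can write $f = z_1 \cdots z_k$ with $k \leq n+1$. Hence near $X_0$,
\begin{equation}\label{eq:loj}
|df| \geq \mathrm{const} \cdot |f|^{1 - 1/(n+1)} .
\end{equation}
Write $\Omega = h \cdot f^*\beta$ on the horizontal distribution, and let $H(t)$ be the maximum of $|h|$ on the fiber over $t \neq 0$. By \eqref{eq:loj}, we have $H(t) = O(|t|^{-2 + 2/(n+1)})$ near $0$. Therefore
$$
E_0 := 2\int_{\PP^1} H\beta < \infty .
$$

We regard a stable section $w$ as a map to $P$. We call $\int w^*\Omega$ its \emph{area}, and we define its \emph{vertical energy} by
$$
E(w) = \int w^*\Omega - \int (h\circ w)\, g^*\beta .
$$
This is the Dirichlet energy of the vertical part of $dw$, bubbles included, so $E(w) \ge 0$. The second integral has absolute value at most $E_0$ over $Q_\epsilon$, and at most $E_0/2$ over $Q'$ or $Q''$.

\subsection{Local analysis of the neck}

Let $R \subset X_0$ be the union of the rational curves of $\Omega$-degree at most $E_0$.

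\begin{definition}
The \textbf{$\delta$-neck} of $Q_\epsilon$ is the set where $|u|, |v| \leq \delta$, with the node removed if $\epsilon = 0$. It is foliated by circles on which $|u|$ and $|v|$ are constant. A \textbf{slice} of a stable section is the image in $P$ of its part over one such circle, including any bubbles attached there.
\end{definition}

The next two propositions apply to stable sections over $Q_\epsilon$, $Q'$ or $Q''$ with $E(w) \leq E_0$. They do not involve the fiber over the node, so they also apply to stable sections of $P \to \PP^1 = Q'$.

\begin{prop}\label{prop:slices}
Let $O \subset P$ be a neighborhood of $R$ and let $\eta > 0$. There is a $\delta > 0$ such that every slice over the $\delta$-neck is either contained in $O$ or has diameter less than $\eta$.
\end{prop}

\begin{proof}
Suppose there is a sequence of counterexamples $w_j$ with $\delta_j \to 0$. Use cylindrical coordinates $(s,\vartheta)$ on the conics in which the offending circle is $\{s = 0\}$. The domains of these coordinates exhaust $\R \times S^1$.

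On each compact subcylinder we have $g \to 0$ and $|dg| = O(|g|)$. By \eqref{eq:loj}, horizontal lifts of $dg$ have norm $O(|g|^{1/(n+1)})$. So the $w_j$ are maps to $Y$ that solve Cauchy--Riemann equations whose inhomogeneous terms tend uniformly to zero. Their energies on the subcylinder are at most $E_0 + o(1)$.

Extend the inhomogeneous terms to all of $Y$ with the same bounds. The graphs of the $w_j$ are then pseudoholomorphic for almost complex structures converging in $C^0$ to the product structure. By Gromov compactness, in the form of \cite{IS00}, a subsequence converges on compact subcylinders to a holomorphic cylinder with trees of spheres attached. The limit is connected, lies in $X_0$, and has area at most $E_0$. By removal of singularities the cylinder extends to a sphere.

The image of the limit is therefore a point or a subset of $R$. Either possibility contradicts the choice of the slices.
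\end{proof}

The fiber $X_0$ is reduced and homologous to $X$, so the integrals of $\alpha \wedge \bar\alpha$ over its components have nonzero sum. Thus $\alpha$ is nonzero on some component, and that component is not uniruled. We may therefore choose a smooth point $z \in X_0 \setminus R$.

Take holomorphic coordinates $(x,t)$ on $Y$ centered at $z$, with $x \in \C^n$ and $f = t$. After rescaling $x$, we may assume that they are defined near a compact set $\{|x| \leq 4,\ |t| \leq t_0\}$ that is disjoint from $R$.

\begin{prop}\label{prop:neck}
The following holds for all sufficiently small $\delta$. Suppose that a stable section, over a connected component of the $\delta$-neck, passes through a point of this chart with coordinate $x_0$, where $|x_0| \leq 2$. Then over that whole component it has no bubbles, stays in the chart, and satisfies $|x - x_0| \leq 1/2$.
\end{prop}

\begin{proof}
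By Proposition \ref{prop:slices}, for small $\delta$ every slice that meets $\{|x| \leq 3\}$ lies in the chart, and $x$ varies by at most $1/8$ on it. Such a slice contains no bubbles, since a chart contains no holomorphic spheres.

In the chart, the horizontal lift of $\partial_t$ is $\partial_t + \psi(x,t)\partial_x$ with $\psi$ bounded. The equation for a section is thus $\bar\partial x = \psi\, \bar\partial g$. Let $\mu(s)$ be the average of $x$ over the circle with coordinate $s$. Averaging the equation over $\vartheta$ gives
$$
|\mu'(s)| \leq \mathrm{const}\cdot(|u| + |v|).
$$
The integral of the right side along the $\delta$-neck is $O(\delta)$, uniformly in $\epsilon$, so we may assume that it is at most $1/8$.

Starting from the given point, we conclude that $|x - x_0| \leq 3/8$ for as long as the slices meet $\{|x| \leq 3\}$. By continuity they never cease to do so.
\end{proof}

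\begin{proof}[Proof of Theorem \ref{thm:sections}]
Fix $\delta$ as in Proposition \ref{prop:neck}. For $0 \le \epsilon \le \delta^2$, let $\zeta_\epsilon \in \calZ$ be the point over $(u,v) = (\delta, \epsilon/\delta)$ with $x = 0$. Let $\calM_\epsilon$ be the space of stable sections over $Q_\epsilon$ of area zero through $\zeta_\epsilon$. All of these satisfy $E(w) \leq E_0$.

We first compute the count for $\epsilon > 0$. The map $g|_{Q_\epsilon}$ takes values in the contractible set $\PP^1 \setminus \{0\}$. Contracting it deforms the closed symplectic manifold $\calZ|_{Q_\epsilon}$ to $X \times \PP^1$, and takes the class of $\Omega$ to that of $\omega$. For a product almost complex structure, the stable sections of area zero are the constant ones. They are regular, and exactly one passes through each point. Hence
\begin{equation}\label{eq:one}
\deg\,[\calM_\epsilon]^{\vir} = 1 .
\end{equation}

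Next we check the hypotheses of Theorem \ref{thm:gluing}, with $V = \{|x| < 1\} \subset X_0$.

Consider a stable section of $P$ through $\zeta_0$ with $E(w) \leq E_0$. By Proposition \ref{prop:neck}, its main component meets $X_0$ at a point with $|x| \leq 1/2$. This point is not in $R$, so there are no bubbles in $X_0$. In particular the section lies in $P^\circ$.

For $|a| \leq E_0/2$, let $\calM'_a$ be the space of \emph{all} stable sections of $P$ of area $a$ through $\zeta_0$. These have $E(w) \leq E_0$. So $\calM'_a$ is a compact space of stable sections of $\calZ$ over $Q'$, it maps to $V$, and its virtual degree is $n_a$.

Let $\calM''_a$ be the space of stable sections over $Q''$ of area $-a$ that meet the fiber over the node in $V$. These also have $E(w) \leq E_0$, and so have no bubbles over the node. By Proposition \ref{prop:neck} they lie in a fixed compact subset of $\calZ$. Gromov compactness then shows that $\calM''_a \to V$ is proper.

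The two halves of an element of $\calM_0$ have opposite areas, each at least $-E_0/2$. Therefore
$$
\calM_0 = \bigsqcup_{|a| \leq E_0/2} \calM'_a \times_V \calM''_a ,
$$
where only finitely many $\calM'_a$ are nonempty. For $\epsilon > 0$, Proposition \ref{prop:neck} keeps the elements of $\calM_\epsilon$ in the chart over the $\delta$-neck, and outside the neck we have $|g| \geq \delta$. So all elements of $\bigcup \calM_\epsilon$ lie in one compact subset of $\calZ$, and $\bigcup \calM_\epsilon$ is compact.

Since $V$ is a ball, its homology is concentrated in degree zero, and $\ev_*[\calM'_a]^{\vir} = n_a[\pt]$. If every $n_a$ vanished, Theorem \ref{thm:gluing} would contradict \eqref{eq:one}.
\end{proof}

\section{Isotriviality from section counts}\label{sec:isotriviality}

\subsection{The fiberwise quantum product}

Let $\Lambda$ be the field of series $\sum a_j q^{\lambda_j}$ with $a_j \in \C$ and real exponents $\lambda_j \to \infty$. Since $f : P \to \PP^1$ is pseudoholomorphic, a stable map of class $A$ satisfies $F \cdot A \geq 0$. Equality holds exactly when the map lies in a fiber. We define $\Lambda$-multilinear operations on $H^*(P,\Lambda)$ by
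$$
x \circ y = \sum_{F \cdot A = 0} (x*y)_A\, q^{\Omega \cdot A}, \qquad
\langle x,y,z\rangle = \sum_{F\cdot \sigma = 1} \langle x,y,z\rangle_\sigma\, q^{\Omega\cdot\sigma}.
$$
Associativity, for total classes of degree one over $\PP^1$, says that
\begin{equation}\label{eq:wdvv}
\langle x_1 \circ x_2, x_3, x_4\rangle + \langle x_1, x_2, x_3 \circ x_4\rangle
\end{equation}
is graded symmetric. This holds separately for each total homology class.

\begin{prop}\label{prop:products}
Let $x \in H^*(X)$ and $y \in H^*(P)$, and let $b \in H^*(P)$ be a cup multiple of $\bar\alpha$.
\begin{enumerate}
\item We have $F \circ y = F \cup y$.
\item We have $(F \cup b) \circ y = F \cup b \cup y$ and $b \circ \iota_*x = b \cup \iota_*x$.
\item We have $K \circ \alpha = \iota_*\xi$ for some $\xi \in H^*(X,\Lambda)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the divisor axiom.

Let $A \neq 0$ satisfy $F\cdot A = 0$, and let $M \subset P^3$ be the image of the evaluation map for the class $A$. It is compact and lies in the fiber product over $\PP^1$. Write $M_t$ for its fiber over $t$.

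For $|t| < 1$, each projection of $M_t$ lands in the union of the rational curves of degree at most $\Omega \cdot A$ in $f^{-1}(t)$. By Proposition \ref{prop:restrict}(2), the pullbacks of $\alpha$ and $\bar\alpha$ vanish on a neighborhood of $M_t$. Hence their product with the pullback of any class that vanishes on $P \setminus f^{-1}(t)$ is zero on a neighborhood of $M$. By the support property, every invariant whose insertions contain both kinds of factor is zero.

Taking $t \neq 0$ proves (2), because $F$ and $\iota_*x$ vanish away from the fiber $\iota(X)$.

For (3), Poincar\'e duality identifies the image of $\iota_*$ with the orthogonal complement of $\ker \iota^*$. Let $y \in \ker\iota^*$. Since $P \setminus X_0 \cong X \times \C$, the class $y$ vanishes away from $X_0$. Taking $t = 0$ above gives $\langle K, \alpha, y\rangle_A = 0$ for $A \neq 0$. The same holds for $A = 0$, because $K \cup \alpha$ vanishes near $X_0$ by Proposition \ref{prop:restrict}(1).
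\end{proof}

\begin{theorem}\label{thm:vanishing}
For every capped degeneration $P$, we have $\int_P K \cup \alpha \cup \bar\alpha = 0$.
\end{theorem}

\begin{proof}
Define $e \in H^*(X,\Lambda)$ by
$$
\int_X e \cup x = \sum_{F\cdot\sigma = 1} \langle \iota_*x\rangle_\sigma\, q^{\Omega\cdot\sigma} .
$$
The class $e$ is even by the dimension axiom. Its component in degree zero is $\sum n_aq^a$, which is nonzero by Theorem \ref{thm:sections}. So $e$ is invertible for the cup product. Using Proposition \ref{prop:sum}, choose an even class $e' \in H^*(P,\Lambda)$ with $\iota^*e' = e^{-1}$, and put
$$
b = e' \cup \bar\alpha .
$$

First apply the symmetry of \eqref{eq:wdvv} to the orderings $(b, F, \iota_*x, F)$ and $(b, \iota_*x, F, F)$. By Proposition \ref{prop:products}, every product that occurs is a cup product, and $F \cup \iota_*x = F \cup F = 0$. Using the divisor axiom, we find for each $\sigma$ with $F \cdot \sigma = 1$ that
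\begin{equation}\label{eq:first}
\langle F \cup b, \iota_*x, F\rangle_\sigma = \langle b \cup \iota_*x\rangle_\sigma .
\end{equation}
Here both sides are extended $\Lambda$-linearly. By the choice of $b$, summing over $\sigma$ gives
\begin{equation}\label{eq:second}
\langle F \cup b, \iota_*x, F\rangle = \int_X \bar\alpha \cup x .
\end{equation}

Next apply the symmetry to $(K, \alpha, F \cup b, F)$ and $(K, F \cup b, \alpha, F)$. By Proposition \ref{prop:products}, we have $(F \cup b) \circ F = 0$ and $K \circ (F \cup b) = K \cup F \cup b$. The latter class is zero, because $K_X \cup \bar\alpha$ vanishes on $X$. With $\xi$ as in Proposition \ref{prop:products}(3), we are left with
\begin{equation}\label{eq:third}
\langle \iota_*\xi, F \cup b, F\rangle = \pm\langle K, F \cup b, \iota_*(\alpha|_X)\rangle .
\end{equation}

By the divisor axiom and \eqref{eq:first}, the right side of \eqref{eq:third} is, up to sign,
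$$
\sum_{F\cdot\sigma = 1} (K \cdot \sigma)\, \langle b \cup \iota_*(\alpha|_X)\rangle_\sigma\, q^{\Omega\cdot\sigma}.
$$
The class $b \cup \iota_*(\alpha|_X)$ is a $\Lambda$-multiple of the point class of $P$. By the dimension axiom, $\langle\pt\rangle_\sigma$ vanishes unless $c_1(P)\cdot\sigma = 2$, that is, unless $K\cdot\sigma = 0$. So every term of the sum is zero.

By \eqref{eq:second}, the left side of \eqref{eq:third} is, up to sign,
$$
\int_X \xi \cup \bar\alpha = \int_P (K \circ \alpha) \cup \bar\alpha .
$$
This series therefore vanishes. Nonconstant spheres in fibers have positive area, so its coefficient of $q^0$ is $\int_P K \cup \alpha \cup \bar\alpha$.
\end{proof}

\subsection{From capped degenerations to families}

It remains to add up the local contributions.

\begin{theorem}\label{thm:main}
Let $U \to C$ be a smooth polarized family over a smooth curve, with fiber $X$. Suppose that
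\begin{enumerate}
\item the geometric generic fiber has a good minimal model and $p_g(X) > 0$,
\item either $b_1(X) = 0$ or some Chern number of $X$ is nonzero, and
\item the symplectic monodromy has finite image.
\end{enumerate}
Then $U \to C$ is birationally isotrivial.
\end{theorem}

\begin{proof}
Choose $Y \to B$ as in Remark \ref{rmk:model} and $\alpha$ as in Section \ref{sec:capping}. Put
$$
\Gamma = (\sqrt{-1})^{n^2}\alpha\wedge\bar\alpha .
$$
This closed form has nonnegative integral over every effective divisor of $Y$, and positive integral over $X$. If the family were not birationally isotrivial, Theorem \ref{thm:positivity} would give
$$
\int_Y K_{Y/B}\cup\Gamma \ \geq\ c\int_X \Gamma \ >\ 0 .
$$
But the left side is zero by Proposition \ref{prop:sum} and Theorem \ref{thm:vanishing}.
\end{proof}

\begin{cor}\label{cor:canonical}
Let $U \to T$ be a smooth canonically polarized family over a connected quasi-projective variety, with finite symplectic monodromy. If some finite \'etale cover of a fiber has $p_g > 0$, then all fibers are isomorphic.
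\end{cor}

\begin{proof}
Finite \'etale covers and their Hodge numbers persist under smooth deformation, so every fiber satisfies the hypothesis. Any two points of $T$ are joined by a chain of curves. Normalizing and passing to covers, we may assume that $T$ is a smooth affine curve and that $U \cong X \times T$ as symplectic bundles.

Let $X' \to X$ be a finite \'etale cover with $p_g(X') > 0$, which we may take to be connected and Galois. The covering $X' \times T \to U$ is algebraic by the Riemann existence theorem. It is a canonically polarized family $U' \to T$ with trivial symplectic monodromy. Since $K_{X'}^n > 0$, Theorem \ref{thm:main} applies to it.

Birational canonically polarized manifolds are isomorphic, so the general fibers of $U' \to T$ are all isomorphic to a single manifold. Its automorphism group is finite, and the general fibers of $U \to T$ are quotients of it by subgroups. So these fibers fall into finitely many isomorphism classes. The map from $T$ to the separated coarse moduli space of canonically polarized manifolds is therefore constant.
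\end{proof}

\begin{cor}\label{cor:applications}
Let $X$ be a canonically polarized manifold with $p_g(X) > 0$, and let $\omega$ be a K\"ahler form in the class $K_X$.
\begin{enumerate}
\item Let $U \to T$ be a smooth canonically polarized family with $X$ as a fiber, where $T$ is a connected quasi-projective variety with finite fundamental group. Then all fibers are isomorphic to $X$.
\item If $X$ is not an isolated point of its moduli space, then $\pi_0\,\Symp(X,\omega)$ is infinite.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is a special case of Corollary \ref{cor:canonical}. For (2), choose a curve through $X$ in an \'etale chart of the moduli stack. Its normalization carries a non-isotrivial family, whose symplectic monodromy is infinite by Corollary \ref{cor:canonical}.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AMS21]{AMS21} M. Abouzaid, M. McLean and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

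\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Cat79]{Cat79} F. Catanese, \emph{Surfaces with $K^2 = p_g = 1$ and their period mapping}, in Algebraic Geometry (Copenhagen, 1978), Lecture Notes in Math. 732, 1979.

\bibitem[Del68]{Del68} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Del74]{Del74} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[FO99]{FO99} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999).

\bibitem[IS00]{IS00} S. Ivashkovich and V. Shevchishin, \emph{Gromov compactness theorem for $J$-complex curves with boundary}, Int. Math. Res. Not. (2000).

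\bibitem[Kaw85]{Kaw85} Y. Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber spaces}, J. Reine Angew. Math. 363 (1985).

\bibitem[KKMS73]{KKMS73} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, 1973.

\bibitem[Kol87]{Kol87} J. Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, Adv. Stud. Pure Math. 10, 1987.

\bibitem[KLSV18]{KLSV18} J. Koll\'ar, R. Laza, G. Sacc\`a and C. Voisin, \emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier 68 (2018).

\bibitem[LMP99]{LMP99} F. Lalonde, D. McDuff and L. Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. 135 (1999).

\bibitem[LT98]{LT98} J. Li and G. Tian, \emph{Virtual moduli cycles and Gromov--Witten invariants of general symplectic manifolds}, in Topics in Symplectic 4-Manifolds, International Press, 1998.

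\bibitem[LSZ]{LSZ} X. Lu, R. Sun and K. Zuo, \emph{Topological hyperbolicity of moduli spaces of elliptic surfaces}, preprint.

\bibitem[McD00]{McD00} D. McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).

\bibitem[McD10]{McD10} D. McDuff, \emph{Monodromy in Hamiltonian Floer theory}, Comment. Math. Helv. 85 (2010).

\bibitem[McL19]{McL19} M. McLean, \emph{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. 23 (2019).

\bibitem[Par16]{Par16} J. Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016).

\bibitem[Pie24]{Pie24} A. Pieloch, \emph{Sections and unirulings of families over $\PP^1$}, Geom. Funct. Anal. 34 (2024).

\bibitem[Sei97]{Sei97} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

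\bibitem[Sei08]{Sei08} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, in Symplectic 4-Manifolds and Algebraic Surfaces, Lecture Notes in Math. 1938, 2008.

\bibitem[Tod80]{Tod80} A. Todorov, \emph{Surfaces of general type with $p_g = 1$ and $(K,K) = 1$. I}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem[Vie83]{Vie83} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension II}, in Classification of Algebraic and Analytic Manifolds, Progr. Math. 39, 1983.

\bibitem[VZ01]{VZ01} E. Viehweg and K. Zuo, \emph{On the isotriviality of families of projective manifolds over curves}, J. Algebraic Geom. 10 (2001).

\end{thebibliography}

\end{document}
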